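# Absolutely continuous spectrum and absence of eigenvalues on universal covers of negatively curved manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed manifold that admits a negatively curved metric, and give it an arbitrary Riemannian metric. We prove that the Dirac operator and the Laplacian on the universal cover have absolutely continuous spectrum at almost every point of their spectra. In odd dimensions the absolutely continuous spectrum of the Dirac operator is $\mathbb R$. In dimension two we also prove that there are no $L^2$ eigenspinors and no $L^2$ eigenfunctions.

## 1. Introduction

### Known results

A. and S. Moroianu [MM] proved that the Dirac operator has no $L^2$ eigenspinors if the metric has an end $f(x)^2(dx^2+h)$ with $h$ complete and $\int_0^\epsilon f=\infty$. This includes hyperbolic space. Lott [Lo] had excluded $L^2$ harmonic spinors in the presence of a conformal boundary.

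For the Laplacian, absolute continuity or absence of embedded eigenvalues is known under conditions at infinity, by Xavier [Xa], Donnelly–Garofalo [DG] and Mazzeo [Ma]. Ballmann–Mukherjee–Polymerakis [BMP] proved absolute continuity on Hadamard manifolds that are homogeneous, or negatively curved and asymptotically harmonic.

These results leave open a basic case, the universal cover of a closed manifold of variable negative curvature, whose geometry does not simplify at infinity. Whether its Laplacian can have eigenvalues is an old question, sometimes attributed to Sullivan. The spectrum is known to be a locally finite union of intervals and points [BS, La, MY, Pu]. To my knowledge, for a general metric, neither the absence of eigenvalues nor the existence of any absolutely continuous spectrum was known, even for surfaces.

Floquet theory [Th] treats abelian covering groups, and algebraicity of Green functions treats trees [ABS]. For discrete operators there are three recent results:

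- Bordenave [Bo] proved logarithmic regularity of spectral measures for classes of groups that include surface groups.
- Nachmias [Na] excluded eigenfunctions on regular hyperbolic tilings.
- Becker–Oltman [BO] obtained absolutely continuous spectrum for *random* potentials on the $\{4,5\}$ tiling, by an argument that averages over the disorder.

### New results

Let $\Gamma$ be the fundamental group of a closed manifold of negative sectional curvature. Let $W$ be any connected Galois cover, with group $\Gamma$, of a closed Riemannian manifold. A *periodic operator* $L$ is one of the following:

- **(a)** the lift to $W$ of a formally self-adjoint elliptic operator of first order;
- **(b)** the lift to $W$ of a formally self-adjoint operator of Laplace type;
- **(c)** a self-adjoint matrix over $\mathbb C\Gamma$, acting on $\ell^2(\Gamma)^n$.

Coefficients are smooth, and vector bundles are allowed. Let $\tau$ be the von Neumann trace and $\mu(B)=\tau(1_B(L))$ the density of states. This measure is locally finite and has the same null sets as the spectral resolution of $L$.

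**Theorem A.** *For every periodic operator $L$, the set*
$$\{E\in\operatorname{Spec}L:\ \mu([E-r,E+r])=o(r)\text{ as }r\to0\}$$
*is countable. Hence the absolutely continuous part of $\mu$ has positive density at Lebesgue-almost every point of $\operatorname{Spec}L$. Moreover, $\operatorname{Spec}_{ac}L$ is $\operatorname{Spec}L$ with its isolated points removed.*

**Corollary.** *Let $M$ be a closed manifold admitting negative curvature, and lift any metric on $M$ to $\widetilde M$. Then $\operatorname{Spec}_{ac}\Delta$ contains an interval starting at the bottom of the spectrum. If $\dim M$ is odd, the Dirac operator has $\operatorname{Spec}_{ac}D=\mathbb R$.*

Case (c) includes the adjacency operator of every regular hyperbolic tiling, with any periodic potential.

**Theorem B.** *Let $\Sigma$ be a closed surface with $\chi(\Sigma)<0$, with any Riemannian metric and any smooth real function $V$. On the universal cover, $\Delta+V$ has no $L^2$ eigenfunctions and $D+V$ has no $L^2$ eigenspinors. Consequently $\operatorname{Spec}=\operatorname{Spec}_{ac}$ for both operators.*

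The $L^2$ harmonic 1-forms on $\mathbb H^2$ show that isolated points can occur in Theorem A, and that Theorem B fails for general systems. We do not exclude additional singular continuous spectrum, nor eigenvalues in dimension at least three.

### Methods

Theorem A follows from a gap-labelling theorem that needs no gap: the mass of $\mu$ between two points of zero density lies in a fixed countable set. The model is Connes' proof that traces of projections are indices for free groups [Co]. We use the Mishchenko–Kasparov direction maps, in the form of [CGM], and Quillen's Chern–Simons cochains [Qu]. The new point is an index formula whose error is controlled by an $H^{1/2}$-type norm. Finite propagation speed bounds that norm by the density of states.

Theorem B uses a nonabelian form of Thomas's complex quasimomentum argument [Th], based on Brown's subharmonicity theorem [Br]. We combine it with holomorphic Morse weights, as in [Bu, GT]. Its proof, in Section 5, can be read independently of Sections 3 and 4.

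## 2. A multilinear estimate

Let $\Gamma$ act freely and cocompactly on a simply connected manifold $X$ of curvature at most $-1$. Fix $o\in X$, identify $x\in\Gamma$ with $xo$, and put $|x|=d(o,x)$. Choose $\beta$ so that balls of radius $R$ have volume $O(e^{\beta R})$. They then contain $O(e^{\beta R})$ orbit points.

Let $\mathcal K$ be a separable Hilbert space and $\mathcal H=\ell^2(\Gamma;\mathcal K)$. In cases (a) and (b), $\mathcal K$ is the space of $L^2$ sections over a relatively compact fundamental domain. Let $\mathcal M$ be the algebra of bounded $\Gamma$-equivariant operators on $\mathcal H$. An element $a$ has blocks $a(x,x')=a(1,x^{-1}x')$, and $\tau(a)=\operatorname{tr}a(1,1)$.

Writing $\|\cdot\|_p$ for Schatten norms, set
$$\mathcal A=\Big\{a\in\mathcal M:\ \sum_xe^{R|x|}\|a(1,x)\|_1<\infty\ \text{ for all }R\ge0\Big\},$$
$$\|a\|_*^2=\sum_x(1+|x|)\,\|a(1,x)\|_2^2 .$$
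Then $\mathcal A$ is a separable Fréchet $*$-algebra. Its defining norms are submultiplicative, so it is closed under entire functions vanishing at $0$. Also $\|a^*\|_*=\|a\|_*$.

Let $\xi:\Gamma\to\mathbb R^\ell$ satisfy
$$|\xi(x)-\xi(x')|\le Ce^{-d(o,[x,x'])},\tag{1}$$
where $[x,x']$ is the geodesic segment. For $F\in C^\infty((\mathbb R^\ell)^{r+1})$ and $a_i\in\mathcal A$, put
$$T_F(a_0,\dots,a_r)=\sum_{x_0,\dots,x_r\in\Gamma}F(\xi(x_0),\dots,\xi(x_r))\operatorname{tr}\big(a_0(x_0,x_1)\cdots a_r(x_r,x_0)\big).$$
We say that a function *vanishes to order $q$* at a point if all its derivatives of order less than $q$ vanish there.

**Lemma 1.** *Let $r\ge1$ and $q>\ell+\beta$. Let $\chi\in C^\infty(\mathbb R^\ell)$ be such that $\chi\circ\xi$ is supported in a finite set $S$. Suppose $(1-\chi(\xi_0))F(\xi_0,\dots,\xi_r)$ vanishes to order $q$ on the diagonal $\xi_0=\dots=\xi_r$. Then $T_F$ converges absolutely, and*
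$$|T_F(a_0,\dots,a_r)|\le C\,\big(\max_i\|a_i\|\big)^{r-1}\big(\max_i\|a_i\|_*\big)^2.\tag{2}$$
*The constant is uniform when $|S|$ is bounded and $F,\chi$ range over bounded subsets of $C^\infty$.*

*Proof.* For $Q\subset\mathbb R^\ell$, let $1_Q$ be the projection onto $\ell^2(\xi^{-1}Q;\mathcal K)$. We first show that if $\operatorname{dist}(Q,Q')\ge\epsilon$, with $\epsilon\le1$, then
$$\|1_Q\,a\,1_{Q'}\|_2^2\le C\epsilon^{-\beta}\|a\|_*^2.\tag{3}$$
Suppose $\xi(x)\in Q$ and $\xi(xg)\in Q'$. By (1), $x^{-1}$ lies within $\log(C/\epsilon)$ of $[o,g]$. For fixed $g$ there are $O((1+|g|)\epsilon^{-\beta})$ such $x$. Summing over $g$ gives (3).

Since $\xi$ is bounded, we may assume that $F$ has compact support. Write $F=F'+F''$ with $F'=\chi(\xi_0)F$.

The sum for $F'$ converges absolutely, because $x_0\in S$. For $F''$, let $R$ be the length of the closed polygon $x_0,\dots,x_r$. By (1), the coefficient is $O(e^{q(R-|x_0|)})$. Absolute convergence follows from $q>\beta$ and the definition of $\mathcal A$.

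Fourier inversion writes any $F_1\in C_c^\infty$ as a superposition, of total mass $C\|\widehat F_1\|_{L^1}$, of products $\prod_je^{is_j\cdot\xi_j}$. Each factor acts on $\mathcal H$ as a diagonal unitary $U_j$. Thus $T_{F'}$ is a superposition of traces
$$\operatorname{Tr}(\Pi U_0a_0U_1\cdots U_ra_r\Pi),$$
where $\Pi$ projects onto $\ell^2(S;\mathcal K)$. Both $\|\Pi a\|_2$ and $\|a\Pi\|_2$ are at most $|S|^{1/2}\|a\|_*$. This proves (2) for $F'$.

Decompose $F''$ by a Whitney partition of unity off the diagonal. At level $j$ there are $O(2^{j\ell})$ pieces. Each is supported in a product of cubes $Q_0\times\dots\times Q_r$ of side $\epsilon_02^{-j}$, at distance comparable to $2^{-j}$ from the diagonal. Here $\epsilon_0$ is a small constant. By rescaling, the Fourier transform of each piece has $L^1$ norm $O(2^{-jq})$.

Two of the cubes are at distance at least $c2^{-j}$. Each of the two cyclic arcs joining their indices therefore contains a consecutive pair $Q_i,Q_{i+1}$ at distance at least $c'2^{-j}$. In
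$$\operatorname{Tr}(U_01_{Q_0}a_0\,U_11_{Q_1}a_1\cdots a_r1_{Q_0}),$$
use (3) for these two factors and the operator norm for the others. Level $j$ contributes at most $2^{j(\ell-q+\beta)}$ times the right side of (2), and this is summable. ∎

## 3. Quantization of the trace

**Proposition 2.** *There are an entire function $\Phi$ with $\Phi(0)=0$, $\Phi(1)=1$, and a countable set $\Lambda\subset\mathbb C$, with the following property. Let $(a_\eta)_{0<\eta\le1}$ be a continuous family of self-adjoint elements of $\mathcal A$ such that*
$$\|e^{2\pi ia_\eta}-1\|_*\to0\qquad(\eta\to0).$$
*Then $\tau(\Phi(a_\eta))$ converges to an element of $\Lambda$.*

We construct a cyclic cocycle with countably many periods. We then show that it equals a nonzero multiple of the trace, plus the coboundary of a cochain satisfying (2).

### 3.1. Direction maps

Embed the tangent bundle of $X/\Gamma$ isometrically in a trivial bundle with fibre $\mathbb R^N$, where $N$ is even. Let $Y$ be the total space of its orthogonal complement. It is a parallelizable $N$-manifold, which we orient. Its $\Gamma$-cover is
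$$\widetilde Y=\{z=(y,w):\ y\in X,\ w\perp T_yX\subset\mathbb R^N\}.$$

For $x\in\Gamma$ put
$$\theta(y,x)=\frac{\exp_y^{-1}x}{\max(1,d(y,x))}\in\mathbb R^N .$$
By Hessian comparison, $\theta$ is Lipschitz in $y$, uniformly in $x$. Triangle comparison with $\mathbb H^2$ gives
$$|\theta(y,x)-\theta(y,x')|\le Ce^{-d(y,[x,x'])}.\tag{4}$$

Choose a $\Gamma$-invariant, locally finite smooth partition of unity $(\chi_i)$ on $X$, with equivariantly chosen points $y_i\in\operatorname{supp}\chi_i$. Take it so fine that $|\theta(y,x)-\theta(y_i,x)|\le1/4$ on $\operatorname{supp}\chi_i$, for all $x$. Let $\lambda:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define $\kappa_x:\widetilde Y\to\mathbb R^N$ by
$$\kappa_x(z)=w+\lambda(|w|)\sum_i\chi_i(y)\,\theta(y_i,x).$$
These maps have three properties.

- **(K1)** We have $\kappa_{\gamma x}(\gamma z)=\kappa_x(z)$, and $\kappa_x=w$ for $|w|\ge2$. On $\{|w|\le2\}$, all derivatives are bounded uniformly in $x$.
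- **(K2)** We have $|\kappa_x|\ge3/4$ unless $|w|<1$ and $d(y,x)<1$. Over the ball $\{|v|<3/4\}$, the map $\kappa_x$ has degree $\pm1$.
- **(K3)** We have $|\kappa_x(z)-\kappa_{x'}(z)|\le Ce^{-d(y,[x,x'])}$.

For (K2), note that $\kappa_x$ is within $1/4$ of the orthogonal sum $w+\lambda(|w|)\theta(y,x)$. That map has norm at least $1$ outside the stated set. Its only zero is $(x,0)$, and this zero is nondegenerate.

Fix a compact set $Y_0\subset\widetilde Y$ whose translates cover $\{|w|\le2\}$. Only finitely many $\chi_i$ occur near $Y_0$. Let $\xi(x)\in\mathbb R^\ell$ list the corresponding vectors $\theta(y_i,x)$. By (4), $\xi$ satisfies (1). Near $Y_0$ we have $\kappa_x(z)=\kappa(z,\xi(x))$, where $\kappa$ is smooth and affine in $\xi$.

Fix an even integer $q>\ell+\beta$, and put
$$k=2N+2+q,\qquad m=2k-N.$$
Thus $m$ is even. We use Lemma 1 in the following form.

**(∗)** *Let $F_z(\xi_0,\dots,\xi_r)$ be smooth in all variables. Suppose it vanishes to order $q$ at every $(\xi,\dots,\xi)$ with $|\kappa(z,\xi)|>1/2$. Then $T_{F_z}$ satisfies (2), uniformly for $z\in Y_0$.*

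Indeed, take $\chi(\xi)=\chi_0(\kappa(z,\xi))$, where $\chi_0=1$ for $|v|\le0.6$ and $\chi_0=0$ for $|v|\ge0.7$, and use (K2).

### 3.2. A cyclic cocycle

Let $\mathbb S$ be an irreducible complex Clifford module for $\mathbb R^{N+1}$, with $\mathsf c(n)$ Hermitian and $\mathsf c(n)^2=|n|^2$. Choose a smooth map $\nu:\mathbb R^N\to S^N$ of degree one, equal to a constant $\nu_\infty$ for $|v|\ge1/2$. Put
$$P(v)=\tfrac12\big(1+\mathsf c(\nu(v))\big),\qquad P_\infty=\tfrac12\big(1+\mathsf c(\nu_\infty)\big).$$
Since $\mathbb R^N$ is contractible, $P=GP_\infty G^*$ for a smooth map $G:\mathbb R^N\to U(\mathbb S)$. Set
$$s(v,v')=G(v)P_\infty G(v')^*-P_\infty .$$
Then $s(v,v)=0$ for $|v|\ge1/2$.

Let $G_z$ be the diagonal unitary on $\mathcal H\otimes\mathbb S$ with entries $G(\kappa_x(z))$. Define two homomorphisms and their difference:
$$\alpha_0(a)=a\otimes P_\infty,\qquad\alpha_1(a)(z)=G_z\,\alpha_0(a)\,G_z^*,\qquad\sigma=\alpha_1-\alpha_0 .$$
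The blocks of $\sigma(a)(z)$ are $a(x,x')\otimes s(\kappa_x(z),\kappa_{x'}(z))$.

Let $\mathcal J$ be the space of equivariant $C^2$ maps from $\widetilde Y$ to the Schatten class $S_q(\mathcal H\otimes\mathbb S)$ that vanish for $|w|\ge2$. It is a separable Banach algebra. We claim that
$$\sigma(a)\in\mathcal J,\qquad\|\sigma(a)\|_{\mathcal J}^q\le C\|a\|^{q-2}\|a\|_*^2.\tag{5}$$
Let $T$ be a $z$-derivative of $\sigma(a)$, of order at most three, at a point of $Y_0$. Then $\operatorname{Tr}(T^*T)^{q/2}=T_{F_z}(a^*,a,\dots,a^*,a)$. Here $F_z$ is the trace of a product of $q$ matrices, each vanishing at the diagonal points in (∗). So (∗) gives (5).

Let $\mathcal C$ be the operator norm closure of $\alpha_0(\mathcal A)$, and let
$$\mathcal B=\{(b,b'):\ b\in\mathcal C,\ b'-b\in\mathcal J\}.$$
This is a separable Banach algebra, and $\iota=(\alpha_0,\alpha_1):\mathcal A\to\mathcal B$ is a continuous homomorphism. We also write $\alpha_0,\alpha_1$ for the two coordinate homomorphisms on the unitization $\mathcal B^+$, and $\sigma$ for their difference.

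We recall the Chern–Simons construction of [Qu]. Let $\alpha_0,\alpha_1$ be homomorphisms from an algebra to operator-valued functions on a manifold, with $d\alpha_0=0$. Multilinear maps from the algebra to operator-valued forms make up a differential graded algebra under concatenation, with Koszul signs. The degree is the number of arguments plus the form degree. The differential $\partial$ is the sum of $d$ and the bar differential. The operator trace followed by signed cyclic symmetrization, denoted $\operatorname{Tr}^\natural$, kills graded commutators. It carries the bar differential to the Hochschild coboundary $b$, up to sign.

Since $\alpha_0$ and $\alpha_1$ are homomorphisms, $\alpha_t=\alpha_0+t\sigma$ has curvature
$$R_t=\partial\alpha_t+\alpha_t^2=t\,d\sigma+(t^2-t)\sigma^2 .$$
The Bianchi identity gives the usual transgression formula:
$$\mathrm{cs}:=\int_0^1\operatorname{Tr}^\natural(\sigma R_t^k)\,dt,\qquad\partial\,\mathrm{cs}=\frac1{k+1}\operatorname{Tr}^\natural(d\sigma)^{k+1}.$$
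Let $\mathrm{cs}_j$ be the component of form degree $j$. It is a cyclic cochain with $2k-j+1$ arguments. Each of its terms has $j$ factors $d\sigma$ and $2(k-j)+1$ factors $\sigma$. Comparing form degrees gives
$$d\,\mathrm{cs}_j=\pm\,b\,\mathrm{cs}_{j+1}\qquad(0\le j<k).\tag{6}$$

Apply this to $\mathcal B^+$. Every trace in the computation contains at least $k\ge q$ factors in $S_q$, so it is defined. The resulting forms descend to compactly supported forms on $Y$. By (6) and Stokes' theorem,
$$\phi=\int_Y\mathrm{cs}_N$$
is a cyclic $m$-cocycle on $\mathcal B^+$. It satisfies
$$|\phi(b_0,\dots,b_m)|\le C\prod_i\|\sigma(b_i)\|_{\mathcal J}.\tag{7}$$

### 3.3. Comparison with the trace

**Lemma 3.** *There are a constant $c\ne0$ and a continuous cyclic $(m-1)$-cochain $\Psi$ on $\mathcal A$, satisfying (2), such that*
$$\iota^*\phi(a_0,\dots,a_m)=c\,\tau(a_0\cdots a_m)+b\Psi(a_0,\dots,a_m).$$

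*Proof.* **Step 1: admissible forms.** Call a smooth form on $(\mathbb R^N)^{r+1}$ *admissible* if:

- cyclic permutation of the factors multiplies it by $(-1)^r$;
- its coefficients vanish to order $q$ at every $(v,\dots,v)$ with $|v|\ge1/2$.

Let $p_i$ omit the $i$th factor, and put $\delta=\sum_i(-1)^ip_i^*$. Then $\delta^2=0$, $\delta d=d\delta$, and $\delta$ preserves admissibility.

For an admissible $N$-form $\omega$, with $r\ge1$, define
$$c_\omega(x_0,\dots,x_r)=\int_{\widetilde Y}(\kappa_{x_0},\dots,\kappa_{x_r})^*\omega,$$
$$\langle\omega\rangle(a_0,\dots,a_r)=\sum_{x_0=1,\ x_1,\dots,x_r}c_\omega(x_0,\dots,x_r)\operatorname{tr}\big(a_0(x_0,x_1)\cdots a_r(x_r,x_0)\big).$$
By (K1)–(K3), the integrand vanishes for $|w|\ge2$ and is $O(e^{q(R-d(o,y))})$, where $R=\max|x_i|$. So the integral and the sum converge absolutely.

The function $c_\omega$ is $\Gamma$-invariant. Hence $\langle\omega\rangle$ is a continuous cyclic cochain, and the definitions give $b\langle\omega\rangle=-\langle\delta\omega\rangle$.

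By equivariance we may instead sum over all $x_0$ and integrate over a fundamental domain in $Y_0$. This writes $\langle\omega\rangle$ as an integral of expressions $T_{F_z}$ as in (∗). Therefore $\langle\omega\rangle$ satisfies (2).

Let $\omega_j$ be the $j$-form on $(\mathbb R^N)^{2k-j+1}$ obtained from the formula for $\mathrm{cs}_j$ by replacing $\sigma(a_i)$ with $s(v_i,v_{i+1})$, with cyclic indices. Equivalently, apply the Chern–Simons construction to the homomorphisms
$$E_{il}\mapsto E_{il}\otimes P_\infty,\qquad E_{il}\mapsto E_{il}\otimes G(v_i)P_\infty G(v_l)^*$$
of a matrix algebra, and evaluate on the matrix units $E_{01},E_{12},\dots,E_{2k-j,0}$.

For $N\le j\le2N+2$, each term of $\omega_j$ has at least $q$ undifferentiated factors $s$, so $\omega_j$ is admissible. After changing the signs of some $\omega_j$ with $j>N$, equation (6) becomes
$$d\omega_j=\delta\omega_{j+1}\qquad(N\le j<2N+2).$$
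Computing operator traces by blocks gives $\iota^*\phi=\langle\omega_N\rangle$.

**Step 2: there is an admissible $N$-form $\psi$ such that $\omega_N-\delta\psi$ is closed.** Let $K$ be the de Rham homotopy operator of the contraction
$$(v_i)_i\mapsto\big(\bar v+t(v_i-\bar v)\big)_i,\qquad0\le t\le1,$$
where $\bar v$ is the barycentre. The contraction commutes with permutations and fixes the diagonal, so $K$ preserves admissibility. The diagonal has dimension $N$, so $dK+Kd=1$ on forms of degree greater than $N$.

We claim that $(\delta K)^{N+2}=0$. This operator is a signed sum of pullbacks, each followed by integration over $\mathbf t\in[0,1]^{N+2}$. Each pullback is by a map that omits some of the $v_i$ and applies one common homothety $v\mapsto\rho(\mathbf t)v+v_*(\mathbf t,\mathbf v)$ to the others. Homotheties form a space of dimension $N+1$. The derivative in $\mathbf t$ therefore has rank at most $N+1$, and the component containing $dt_1\wedge\dots\wedge dt_{N+2}$ vanishes. This proves the claim.

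Put $\psi_{2N+3}=0$. For $j=2N+2,\dots,N$, define successively
$$\psi_j=K(\omega_j-\delta\psi_{j+1}),\qquad\varepsilon_j=d(\omega_j-\delta\psi_{j+1}).$$
All the $\psi_j$ are admissible. For $j>N$ we have $\omega_j-\delta\psi_{j+1}=d\psi_j+K\varepsilon_j$. Applying $\delta$ gives $\varepsilon_{j-1}=\delta K\varepsilon_j$. Hence
$$\varepsilon_N=(\delta K)^{N+2}\varepsilon_{2N+2}=0 .$$
Take $\psi=\psi_{N+1}$ and $\Psi=-\langle\psi\rangle$.

**Step 3: the closed form $\omega=\omega_N-\delta\psi$ gives a multiple of the trace.** Deform each $\kappa_{x_i}$ linearly to $\kappa_{x_0}$. The pullback of $\omega$ changes by an exact form. This form and its primitive vanish for $|w|\ge2$ and are $O(e^{-q\,d(o,y)})$. Since $q>\beta$, the integral does not change. By (K2),
$$c_\omega(x_0,\dots,x_m)=\pm\int_{\mathbb R^N}\operatorname{diag}^*\omega=:c,$$
with a sign independent of the $x_i$. Thus $\langle\omega\rangle(a_0,\dots,a_m)=c\,\tau(a_0\cdots a_m)$, and $\langle\omega_N\rangle=\langle\omega\rangle+b\Psi$.

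**Step 4: $c\ne0$.** Cyclic permutation of the $m$ variables of $\psi$ changes its sign and fixes the diagonal. So $\psi$ restricts to zero on the diagonal, and hence so does $\delta\psi$.

On the diagonal, $s=\frac12\mathsf c(\nu-\nu_\infty)$, and $s^2=\frac14|\nu-\nu_\infty|^2$ is scalar. The cochain $\sigma^2$ has two arguments and form degree zero, so moving it produces no Koszul sign. We may therefore expand $R_t^k$ by the binomial theorem. Since $m$ is even, cyclic symmetrization multiplies the result by $m+1$. This gives
$$\operatorname{diag}^*\omega_N=\pm(m+1)\binom kN\Big(\int_0^1t^N(t^2-t)^{k-N}dt\Big)\,(s^2)^{k-N}\operatorname{tr}\big(s\,(ds)^N\big).$$
The form $\mathsf c(d\nu)^N$ is a nonzero constant times $\mathsf c(\nu)\,\nu^*\mathrm{vol}_{S^N}$. Also $\langle\nu-\nu_\infty,\nu\rangle=\frac12|\nu-\nu_\infty|^2$. Thus $c$ is a nonzero multiple of
$$\int_{S^N}|n-\nu_\infty|^{2(k-N)+2}\,dn>0.\qquad∎$$

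### 3.4. Proof of Proposition 2

Let $\mathcal G$ be the group of invertible elements in $1+\mathcal B$, and let $\mathcal G_0=\{u\in\mathcal G:\sigma(u)=0\}$. On $\mathcal G$ consider the 1-form
$$\Omega=\phi(u^{-1}du,\ u^{-1},u,\dots,u^{-1},u).$$

This form is closed. To see this, regard $\phi$ as a closed graded trace $\int b_0\,\mathsf db_1\cdots\mathsf db_m$ on universal differential forms [Co]. Put $\Theta=u^{-1}(d+\mathsf d)u$. Then $(d+\mathsf d)\Theta^{m+1}=-\Theta^{m+2}$, which is a graded commutator. So $\int\Theta^{m+1}=\pm(m+1)\Omega$ is closed.

By (7), $\Omega$ vanishes on $\mathcal G_0$, which is an open subset of an affine subspace. Consider piecewise $C^1$ paths in $\mathcal G$ from $1$ to $\mathcal G_0$. Linear homotopy shows that the integral of $\Omega$ is a locally constant function of the path, in the uniform topology. This path space is separable. Hence these integrals form a **countable** set $\Lambda_0$.

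Now let $a=a^*\in\mathcal A$, and suppose that $\epsilon=\|e^{2\pi ia}-1\|_*$ is small. Put $u_t=e^{2\pi ita}\in1+\mathcal A$ and $v_t=u_t^{-1}$. Form a path in two parts. First follow $\iota(u_t)$ for $0\le t\le1$. Then follow the straight segment from $\iota(u_1)=(U,U')$ to $(U,U)\in\mathcal G_0$.

The operator $U$ is unitary, and $\|U'-U\|_{\mathcal J}=O(\epsilon^{2/q})$ by (5). A Neumann series shows that the segment lies in $\mathcal G$, and that $\sigma$ of the inverse is also $O(\epsilon^{2/q})$ along it. By (7), and since $m+1\ge q$, the segment contributes $O(\epsilon^2)$ to $\int\Omega$.

On the first part we use Lemma 3. By (7), we may replace the arguments $u,v$ of $\phi$ by $u-1,v-1$. Since $v\dot u=2\pi ia$ and $(v-1)(u-1)=(2\sin\pi ta)^2$, the trace term contributes $2\pi ic\,C_m\,\tau(\Phi(a))$, where
$$C_m=\int_0^1(2\sin\pi t)^m\,dt,\qquad\Phi(x)=\frac1{C_m}\int_0^x(2\sin\pi t)^m\,dt .$$

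Extend $\Psi$ to the unitization so that it vanishes whenever an argument is $1$. By cyclicity, $b\Psi$ has the same property. Using $uv=1$, $v\dot uv=-\dot v$ and cyclicity, we get
$$\begin{aligned}b\Psi(v\dot u,v,u,\dots,v,u)&=-\Psi(\dot v,u,\dots,v,u)-\Psi(v,\dot u,\dots,v,u)\\&=-\frac2m\,\frac d{dt}\Psi(v,u,\dots,v,u).\end{aligned}$$
The contribution of this term therefore depends only on the endpoint $u_1$. It is $O(\epsilon^2)$ by (2). Altogether,
$$\int\Omega=2\pi ic\,C_m\,\tau(\Phi(a))+O(\epsilon^2),\tag{8}$$
with a constant independent of $a$.

For $a=a_\eta$ with $\eta$ small, the path depends continuously on $\eta$. The left side of (8) is thus a fixed element of $\Lambda_0$. Letting $\eta\to0$ proves the proposition, with $\Lambda=(2\pi ic\,C_m)^{-1}\Lambda_0$. ∎

## 4. Proof of Theorem A and the Corollary

Define an operator $A$ and a class of *allowed* functions as follows.

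- In case (a), $A=L$, and all functions are allowed.
- In case (b), $A=\sqrt{L+C_0}$ with $L+C_0\ge1$, and even functions are allowed.
- In case (c), $A=\arccos(L/C_0)$ with $C_0>\|L\|$, and even $2\pi$-periodic functions are allowed.

These changes of variable are diffeomorphisms near the spectrum. It suffices to prove the countability statement for $A$ and its density of states $\mu_A$.

We use two standard facts. First, let $f$ be bounded and allowed, with $\operatorname{supp}\hat f\subset[-R,R]$ and $R\ge1$. Then
$$f(A)(1,x)=0\qquad\text{for }|x|>C_1R.\tag{9}$$
In cases (a) and (b) this is finite propagation speed, together with the Švarc–Milnor lemma. In case (c), $f(A)$ is a polynomial in $L$ of degree at most $R$.

Second, by elliptic regularity, $(1+A^2)^{-j}$ followed by restriction to a fundamental domain is Hilbert–Schmidt for large $j$. So $\mu_A$ has polynomial growth, and
$$\|f(A)(1,x)\|_1\le C\sup_{E\in\operatorname{Spec}A}(1+E^2)^{2j}|f(E)|.\tag{10}$$

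Let $Z$ be the set of $E\in\operatorname{Spec}A$ with $\mu_A([E-r,E+r])=o(r)$. Take $E_0<E_1$ in $Z$, and put $I=[E_0,E_1]$. In the three cases, let $\tilde I$ be $I$, $I\cup(-I)$, and $(I\cup(-I))+2\pi\mathbb Z$, respectively.

Fix a real even Schwartz function $\rho$ with $\int\rho=1$ and $\operatorname{supp}\hat\rho\subset[-1,1]$. Write $\rho_\eta=\eta^{-1}\rho(\cdot/\eta)$, and set
$$f_\eta=1_{\tilde I}*\rho_\eta,\qquad a_\eta=f_\eta(A),\qquad g_\eta=e^{2\pi if_\eta}-1 .$$
By (9) and (10), $a_\eta$ is a continuous self-adjoint family in $\mathcal A$.

For a large fixed $p$, put $w_\eta(E)=(1+\operatorname{dist}(E,\partial\tilde I)/\eta)^{-p}$. Since $\rho$ is Schwartz,
$$|f_\eta-1_{\tilde I}|+|g_\eta|+\eta|g_\eta'|\le Cw_\eta .$$
We also have $w_\eta(E-s)\le w_\eta(E)(1+|s|/\eta)^p$. The mean value theorem then gives
$$|g_\eta-g_\eta*\rho_{1/R}|\le C(R\eta)^{-1}w_\eta\qquad(R\ge1/\eta).$$
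For any bounded $g$ we have $\sum_x\|g(A)(1,x)\|_2^2=\int|g|^2d\mu_A$. Applying (9) to $g_\eta*\rho_{1/R}$, we obtain
$$\sum_{|x|>C_1R}\|g_\eta(A)(1,x)\|_2^2\le C\min\big(1,(R\eta)^{-2}\big)\int w_\eta^2\,d\mu_A .$$
Integrate over $R>0$, and write $n(r)=\mu_A\{E:\operatorname{dist}(E,\{E_0,E_1\})\le r\}$. This gives
$$\|e^{2\pi ia_\eta}-1\|_*^2\le\frac C\eta\int w_\eta^2\,d\mu_A=2pC\int_0^\infty\frac{n(\eta t)}\eta\,\frac{dt}{(1+t)^{2p+1}} .$$
We have $n(r)=o(r)$ at $0$, and $n(r)\le Cr(1+r)^C$ everywhere. For $p$ large, the right side tends to $0$ by dominated convergence.

Since $E_0$ and $E_1$ are not atoms, $\tau(\Phi(a_\eta))=\int\Phi(f_\eta)\,d\mu_A$ tends to $\mu_A(I)$. Proposition 2 yields
$$\mu_A([E_0,E_1])\in\Lambda\qquad\text{for all }E_0<E_1\text{ in }Z.$$

Fix $E_0\in Z$. The map $E\mapsto\mu_A([E_0,E])$ is at most two-to-one on $\operatorname{Spec}A\cap(E_0,\infty)$, because an open interval meeting the spectrum has positive mass. The same argument applies to the left of $E_0$. Hence $Z$ is countable. By Lebesgue's differentiation theorem, the absolutely continuous density is positive almost everywhere on the spectrum.

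For the last assertion we recall the band structure argument of [BS]. If $E,E'\notin\operatorname{Spec}L$, then $1_{[E,E']}(L)$ is a projection in $C_r^*\Gamma\otimes\mathbb K(\mathcal K)$. For a torsion-free hyperbolic group, every such projection has integer trace [La, MY, Pu]. Since $\mu$ is locally finite, the spectrum is a locally finite union of closed intervals and points. Each nondegenerate interval lies in $\operatorname{Spec}_{ac}L$ by what we have proved. ∎

*Proof of the Corollary.* If the bottom of $\operatorname{Spec}\Delta$ were isolated, it would be a simple eigenvalue with a positive eigenfunction. That function would be $\Gamma$-invariant, and so not in $L^2$. The first band is therefore a nondegenerate interval.

In odd dimensions, a gap in $\operatorname{Spec}D$ forces the coarse index of $D$ to vanish [Ro]. This index is nonzero on a Hadamard manifold [HR], and it is unchanged by a bi-Lipschitz change of metric. So $\operatorname{Spec}D=\mathbb R$, and Theorem A applies. ∎

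## 5. Proof of Theorem B

We keep $\mathcal M$ and $\tau$. Other notation is local to this section. Kernels are taken in $L^2$, and $\dim_\Gamma$ is the trace of the orthogonal projection. By uniform ellipticity, elements of these kernels lie in all Sobolev spaces.

### 5.1. A nonabelian Thomas argument

**Lemma 4.** *Let $L$ be a periodic operator of type (a) or (b). Let $h$ be a smooth real function such that $dh$ is $\Gamma$-invariant. Then*
$$\dim_\Gamma\ker L\le\dim_\Gamma\ker(e^{-h}Le^{h}).$$

*Proof.* The differential operator $L_z=e^{-zh}Le^{zh}$ is $\Gamma$-invariant and polynomial in $z\in\mathbb C$. It differs from $L$ by terms of lower order. For imaginary $z$, the projection onto its kernel is conjugate to that of $L$ by a function of modulus one. So $\dim_\Gamma\ker L_z=d_0:=\dim_\Gamma\ker L$ for these $z$.

Write $L_z(L+i)^{-1}=1+K(z)\in\mathcal M$. Let $e=1_{[-R,R]}(L)$, which has finite trace. By elliptic estimates, for large $R$ we have $\|K(z)(1-e)\|\le1/2$ on $|z|<2$. The $(1-e)$-corner of $1+K(z)$ is then invertible. Its Schur complement $S(z)$ is holomorphic, with values in the finite von Neumann algebra $e\mathcal Me$, and
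$$\dim_\Gamma\ker S(z)=\dim_\Gamma\ker L_z .$$

Suppose that $\dim_\Gamma\ker S(1)<d_0$. Write $S(1)=U|S(1)|$ with $U$ unitary in $e\mathcal Me$. For small $\epsilon>0$, the projection $p=1_{[0,\epsilon]}(|S(1)|)$ has $\tau(p)<d_0$. Put $T(z)=S(z)+Up$. Then $T(1)$ is invertible. For imaginary $z$, the kernel of $T(z)$ contains $\ker S(z)\cap\ker p$, which is nonzero.

The function $\tau\log(T^*T)$ is subharmonic [Br]. Indeed, it is the decreasing limit of $\tau\log(T^*T+s)$ as $s\downarrow0$, and
$$\partial_z\partial_{\bar z}\,\tau\log(T^*T+s)=s\,\tau\big((T^*T+s)^{-1}T'^*(TT^*+s)^{-1}T'\big)\ge0 .$$
It is finite at $z=1$ and equals $-\infty$ on a line segment. This is impossible, because a segment is not a polar set. ∎

### 5.2. The weight

Passing to a double cover, assume that $\Sigma$ is oriented, and choose a spin structure. Let $X$ be its universal cover. Absorbing the eigenvalue into $V$, we must show that $\ker(D+V)=0$ and $\ker(\Delta+V)=0$.

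The canonical system of $\Sigma$ has no base points. So the holomorphic 1-forms with only simple zeros form a nonempty open set. The map $\vartheta\mapsto[\operatorname{Im}\vartheta]$ is a real isomorphism from holomorphic 1-forms onto $H^1(\Sigma;\mathbb R)$. By density of rational classes and scaling, we can choose $\vartheta$ with simple zeros and with $\operatorname{Im}\vartheta$ having integer periods.

On $X$ write $\vartheta=dF$, with $F=h+ih^*$. For $t\in2\pi\mathbb N$, the function $e^{ith^*}$ is $\Gamma$-invariant. The zeros $p$ of $dF$ form finitely many orbits. By simultaneous Diophantine approximation, we can let $t\to\infty$ through a sequence in $2\pi\mathbb N$ along which
$$\sup_p|e^{ith^*(p)}-1|\to0.\tag{11}$$
We apply Lemma 4 with the weight $th$. All constants below are independent of $t$ and $p$.

### 5.3. The Dirac operator

First, $\ker D=0$, as in [Lo, MM]. Indeed, $X$ is conformally the unit disc, with length element comparable to $|d\zeta|/(1-|\zeta|)$. By conformal covariance, a chiral $L^2$ harmonic spinor corresponds to a holomorphic or antiholomorphic function $f$ with $\int|f|^2(1-|\zeta|)^{-1}<\infty$. The circular means of $|f|^2$ are nondecreasing, so $f=0$.

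Let $v\in L^2$ satisfy $(D+V)(e^{th}v)=0$. Label the chiral components so that $D$ commutes with holomorphic functions on the $+$ component, and with antiholomorphic functions on the $-$ component. The map
$$v\mapsto\varphi=(e^{-ith^*}v^+,\ e^{ith^*}v^-)$$
is an equivariant unitary, and
$$D\varphi=-V\operatorname{diag}(e^{2ith^*},e^{-2ith^*})\,\varphi .$$
In particular, $\|\varphi\|_{H^1}\le C\|\varphi\|$.

Since $dh^*\ne0$ almost everywhere, the Riemann–Lebesgue lemma shows that $Ve^{\pm2ith^*}\to0$ weak-$*$. Apply Rellich's theorem near a fundamental domain and sum over its translates. It follows that these multiplication operators tend to zero in norm as maps $H^1\to H^{-1}$. Hence
$$\|D(1+D^2)^{-1/2}\varphi\|\le\epsilon_t\|\varphi\|,\qquad\epsilon_t\to0 .$$
For large $t$, the projection $1_{[-2\epsilon_t,2\epsilon_t]}(D)$ is therefore injective on the space of these $\varphi$. By Lemma 4,
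$$\dim_\Gamma\ker(D+V)\le\tau\big(1_{[-2\epsilon_t,2\epsilon_t]}(D)\big)\longrightarrow\dim_\Gamma\ker D=0 .$$

### 5.4. The Laplacian

Suppose $\ker(\Delta+V)\ne0$. By Lemma 4, for each $t$ there is a nonzero $v\in L^2$ such that $u=e^{th}v$ solves $(\Delta+V)u=0$. We may take $v$ real. Put
$$\omega=e^{-tF}\partial u .$$
Since $h$ is harmonic, $\int\langle d(v^2),dh\rangle=0$. Therefore
$$2\|\omega\|^2=\|dv+tv\,dh\|^2=\|dv\|^2+t^2\|v\,dh\|^2 .$$
Normalize so that $\|\omega\|=1$. We derive a contradiction as $t\to\infty$.

**Step 1: $\omega$ is almost holomorphic.** The zeros of $dh$ are nondegenerate. So there is a periodic vector field $Q$ with $|Q|\le C|dh|$ and $\operatorname{div}Q+C|dh|^2\ge1$: take a cut-off radial field near each zero. Multiplying by $v^2$ and integrating by parts gives
$$\|v\|^2\le C\big(\|dv\|\,\|v\,dh\|+\|v\,dh\|^2\big)\le C/t .$$
The equation for $u$ gives $|\bar\partial\omega|\le C|v|$.

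Since $X$ is bi-Lipschitz to $\mathbb H^2$, the bottom of the spectrum of $\Delta$ is positive. Hence $\Delta:H^2\to L^2$ is invertible. Solve $\bar\partial\partial\varphi=\bar\partial\omega$ and put $\omega_1=\partial\varphi$. Then
$$\omega=\omega_0+\omega_1,\qquad\omega_0\text{ holomorphic},\qquad\|\omega_1\|_{H^1}\le Ct^{-1/2}.\tag{12}$$
In particular, $\|\omega_0\|\to1$.

Choose disjoint discs $B_p=\{|\zeta|<3r\}$ around the zeros, equivariantly, with coordinates $\zeta=x+iy$ in which $F=F(p)+\zeta^2$. On $B_p$, identify a $(1,0)$-form with its coefficient of $d\zeta$. Let $c_p$ be the value of $\omega_0$ at $p$. The mean value property gives $\sum_p|c_p|^2\le C$.

**Step 2: the $c_p$ are almost real.** Take an even $\chi\in C_c^\infty(-2r,2r)$ equal to $1$ on $[-r,r]$. For large $t$, set
$$m_t=t\,1_{\{|x|\le t^{-1/2}\}}\,\chi(y)\,e^{t\zeta^2}.$$
Rescaling $\zeta$ by $\sqrt t$, and using $\int_{\mathbb R}e^{(x+iy)^2}dy=\sqrt\pi$, gives
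$$\int m_t\to2\sqrt\pi,\qquad\int|\zeta|\,|m_t|\le Ct^{-1/2},\qquad\|m_t\|_{L^{4/3}}\le Ct^{1/4}.$$
The first integral is real, by symmetry in $y$.

Since $u$ is real, $u_y=-2\operatorname{Im}(e^{tF}\omega)$. Integration by parts in $y$ yields
$$\operatorname{Im}\Big(e^{ith^*(p)}\int m_t\,\omega\,dx\,dy\Big)=\frac t2\int_{|x|\le t^{-1/2}}\chi'(y)\,e^{t(x^2-y^2)}\,v\,dx\,dy .$$
The right side is $O(te^{-tr^2})\|v\|_{L^2(B_p)}$. On the left, insert (12). Use Cauchy's estimate for $\omega_0-c_p$ and the embedding $H^1\subset L^4$ for $\omega_1$. We obtain
$$\big|\operatorname{Im}(e^{ith^*(p)}c_p)\big|\le C\Big(t^{-1/2}\|\omega_0\|_{L^2(B_p)}+t^{1/4}\|\omega_1\|_{H^1(B_p)}+\|v\|_{L^2(B_p)}\Big).$$
The $\ell^2$ norm over $p$ of the right side is $O(t^{-1/4})$. With (11), this gives
$$\sum_p(\operatorname{Im}c_p)^2\to0.\tag{13}$$

**Step 3: the $c_p$ are small.** The meromorphic 1-form $\omega_0^2/dF$ has at most simple poles, at the points $p$, with residues $c_p^2/2$. Its norm is integrable on $X$. Away from the zeros this holds because $|dF|$ is bounded below. Near them it follows from the mean value property and the integrability of $1/|\zeta|$.

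Apply Stokes' theorem with an exhausting sequence of cutoff functions having bounded gradients. This gives $\sum_pc_p^2=0$. Taking real parts and using (13),
$$\sum_p|c_p|^2=2\sum_p(\operatorname{Im}c_p)^2\to0.\tag{14}$$

**Step 4: the $c_p$ control $\omega_0$.** Choose cutoffs $\chi_p\in C_c^\infty(B_p)$ equivariantly, equal to $1$ near $p$. The function
$$f=\frac{\omega_0-\sum_pc_p\chi_p\,d\zeta}{dF}$$
is smooth, and holomorphic near each $p$. It lies in $L^2$, by Cauchy's estimate near the zeros. Moreover,
$$\bar\partial f=-\sum_p\frac{c_p\,\bar\partial\chi_p}{2\zeta}.$$
Positivity of the bottom of the spectrum, with $\|df\|^2=2\|\bar\partial f\|^2$, gives $\|f\|^2\le C\sum_p|c_p|^2$. Hence
$$\|\omega_0\|^2\le C\sum_p|c_p|^2 .$$
By (14) this tends to $0$, contradicting $\|\omega_0\|\to1$.

Thus neither operator has eigenvalues. Their spectra then have no isolated points, and Theorem A gives $\operatorname{Spec}=\operatorname{Spec}_{ac}$. ∎
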